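\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}

\def\CO{\mathcal{O}}     \def\F{\mathbb{F}}      \def\ten{\otimes}
\def\ad{\mathrm{ad}}     \def\pr{\mathrm{pr}}    \def\Der{\mathrm{Der}}
\def\Hom{\mathrm{Hom}}   \def\GL{\mathrm{GL}}    \def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}   \def\PSL{\mathrm{PSL}}  \def\Id{\mathrm{Id}}

\title{Lifts of principal blocks and the Donald--Flanigan problem
for finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $n\geq 7$ and every prime power $q$, the group algebras of
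$\GL_n(q)$ and $\PSL_n(q)$ in the defining characteristic have no separable
deformation. The same holds for further families of finite simple groups. Thus
the Donald--Flanigan conjecture fails for simple groups in every positive
characteristic. We deduce this from a $p$-local criterion for arbitrary finite
groups. It forces every deformation of the principal block to have infinite
representation type, and it also restricts the lifts of this block to
characteristic zero.
\end{abstract}

\section{Introduction}

We fix a prime $p$ and a complete discrete valuation ring $\CO$ with
uniformiser $\pi$ whose residue field $k$ has characteristic $p$. We write $K$
for the field of fractions of $\CO$ and $\bar K$ for an algebraic closure of
$K$. A {\it lift} of a finite-dimensional $k$-algebra $\Lambda$ is an
$\CO$-algebra $A$, free of finite rank over $\CO$, with $A/\pi A\cong\Lambda$.
The lifts to $k[[t]]$ are the deformations of Gerstenhaber \cite{Ger}.
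Linckelmann's study \cite{Lin} of integrable derivations treats lifts in equal
and unequal characteristic side by side. His description of $HH^2(A)$ by the
groups $HH^1(A/\pi^rA)$ in \cite[\S 2]{Lin} assumes that $K\ten_\CO A$ is
separable. If $\Lambda=kG$ for a finite group $G$ and $K$ has characteristic
zero, then Maschke's theorem provides such a lift, namely $\CO G$. The
{\it Donald--Flanigan conjecture} \cite{DF} of 1974 predicts that such a lift
also exists for $\CO=k[[t]]$. A weaker form asks only that $K\ten_\CO A$ be
semisimple.

Over sufficiently large fields the conjecture is known for abelian groups
\cite{DF}, for groups with a cyclic or a normal abelian Sylow $p$-subgroup
\cite{Scha, GS1}, for symmetric groups and most other finite reflection groups
\cite{GS2, GGS}, and for generalised quaternion groups and some other
metacyclic groups \cite{Gin, GA}. The group $Q_8$ was proposed as a
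counterexample in \cite{GGi}, but Barnea and Ginosar \cite{BG} found a
separable deformation of its group algebra. Gerstenhaber and Green \cite{GGr}
showed that the conjecture implies $HH^1(kG)\neq 0$ whenever $p$ divides $|G|$,
and this consequence was proved in \cite{FJL}. The conjecture itself is
recorded as open in \cite{ABR}. We show that it fails for the general linear
groups and for many simple groups.

\begin{Theorem}\label{simple}
Let $q$ be a power of $p$, and let $G$ be one of the following groups.

\smallskip\noindent (i)
$\GL_n(q)$, $\SL_n(q)$, $\PGL_n(q)$ or $\PSL_n(q)$, where $n\geq 7$.

\smallskip\noindent (ii)
One of the simple groups $\PSL_5(q)$, $\PSL_6(q)$, $E_6(q)$, or
$\mathrm{P}\Omega^+_{2n}(q)$ with $n\geq 5$ odd, where $q>121$.

\smallskip\noindent (iii)
$\PSL_3(q)$ or $\PSL_4(q)$, where $q>121$ and $q\neq p$.

\smallskip\noindent (iv)
One of the sporadic groups $M_{23}$ and $McL$, where $p=2$.

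\smallskip\noindent
Then for every lift $A$ of $kG$ to $\CO=k[[t]]$, the algebra
$\bar K\ten_\CO A$ has infinite representation type. In particular,
$K\ten_\CO A$ is not separable, and if $k$ is perfect, then it is not
semisimple.
\end{Theorem}

This will be deduced in \S\ref{groupsection} from the next theorem. There $G$
is arbitrary, and $\CO$ may have either characteristic. We regard elementary
abelian $p$-groups as vector spaces over $\F_p$.

\begin{Theorem}\label{criterion}
Let $E$ be a nontrivial elementary abelian $p$-subgroup of a finite group $G$,
and set $N=N_G(E)$. Suppose that the following hold.

\smallskip\noindent (a)
We have $C_G(F)=E$ for every subgroup $F$ of index at most $p$ in $E$.

\smallskip\noindent (b)
For every $x\in E$, every $C_N(x)$-invariant linear form on $E$ and every
$C_N(x)$-invariant alternating bilinear form on $E$ is zero.

\smallskip\noindent
Let $A$ be any lift to $\CO$ of the principal block of $kG$.

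\smallskip\noindent (i)
If $\lambda\in\CO$ and $\lambda\,\Id_A$ factors through a projective
$A$-$A$-bimodule, then $\lambda\in p\CO$.

\smallskip\noindent (ii)
If $\CO$ has characteristic $p$, then $\bar K\ten_\CO A$ has infinite
representation type.
\end{Theorem}

The proof is in \S\S\ref{obstructionsection}--\ref{proofsection}. We try to lift
a general element $a$ of $kE$, one power of $\pi$ at a time, so that its $p$-th
power remains a scalar and its centraliser keeps its rank. The obstructions are
regular functions of $a$. By (a) they are defined outside a subset of
codimension at least two, so they are polynomials. We identify their
coefficients with forms as in (b), so they vanish.

Several ingredients are familiar. General elements of $kE$ are used as in the
work of Dade \cite{Dade} and Carlson \cite{Carl}, and their centralisers are
handled as in the Brauer construction \cite{BrPu}. Derivations arise from
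division by a power of $\pi$, as in \cite{Ger} and \cite[\S 3]{Lin}. The idea of
proving rigidity by extending across a subset of high codimension is that of
Schlessinger's theorem on quotient singularities \cite{Schl}.

\begin{Remark}
For odd $p$, condition (b) says that $N$ has no nonzero fixed point on
$HH^2(kE)$. Statement (i) of Theorem \ref{criterion} says that the kernel of
the map from $\CO$ to the stable centre of $A$, in the sense of
\cite[\S 5]{Broue}, lies in $p\CO$, however ramified $\CO$ may be. Neither (a)
nor (b) can be omitted; see \S\ref{examplesection}. We do not decide the
conjecture for the groups of Lie type missing from Theorem \ref{simple}, such
as $\PSL_3(p)$ or the symplectic and unitary groups.
\end{Remark}

\begin{Notation}
Unadorned tensor products are over $k$. Lifts to $k[t]/(t^m)$ are defined in
the same way as lifts to $\CO$. A {\it scalar} in an algebra over a commutative
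ring $T$ is an element of $T\cdot 1$. We write $\ad(a)(y)=[a,y]=ay-ya$. We denote
by $T[\delta]$ the truncated polynomial ring over $T$ with the relation
$\delta^p=0$.
\end{Notation}

\section{Background material}

In an algebra of characteristic $p$, left and right multiplication by an
element $a$ commute. Hence $\ad(a)^p=\ad(a^p)$ and
$\ad(a)^{p-1}(y)=\sum_{i=0}^{p-1}a^iya^{p-1-i}$. For a scalar $\tau$ with
$\tau^2=0$ this gives
\begin{equation}\label{jacobson}
(a+\tau y)^p=a^p+\tau\,\ad(a)^{p-1}(y).
\end{equation}
If $a^p$ is a scalar in a $T$-algebra, then that algebra is a
$T[\delta]$-module with $\delta$ acting as $\ad(a)$.

We will detect infinite representation type with the following standard
argument.

\begin{Lemma}\label{finitetype}
Let $C$ be a finite-dimensional algebra of finite representation type over an
algebraically closed field $\Omega$. Set $L=\Omega((z))$ and
$C_L=L\ten_\Omega C$. Then the derivative $a'=da/dz$ of any $a\in C_L$ lies in
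$C_La+aC_L$.
\end{Lemma}

\beg�in{proof}
For $c\in C$, right multiplication by $c$ defines a complex $C\to C$ of left
modules. It is the direct sum of a minimal projective presentation of $C/Cc$,
an isomorphism between projective modules, and a complex of the form $Q\to 0$.
By the Krull--Schmidt theorem it is determined up to isomorphism by $C/Cc$.
Thus $C^\times\times C^\times$ has only finitely many orbits on $C$ under left
and right multiplication.

The stabiliser of $c$ is open in the vector space $\{(u,v)\mid uc=cv\}$. So the
orbit of $c$ is a smooth locally closed subvariety of dimension $\dim(Cc+cC)$,
and its tangent space at $c$ is $Cc+cC$. This remains true after extending
$\Omega$. Since there are finitely many orbits, $a$ is an $L$-valued point of one
of them. Differentiating the equations of that orbit shows that $a'$ is a
tangent vector to it at $a$.
\end{proof}

{\it From now until the end of \S\ref{polynomialsection} we assume that $k$ is
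algebraically closed, and that $E$ is a proper nontrivial elementary abelian
$p$-subgroup of $G$ satisfying condition (a) of Theorem \ref{criterion}.}

Set $\Lambda=kG$, $R=kE$ and $J=J(R)$. Let $X$ be the span of $G\setminus E$.
Then $\Lambda=R\oplus X$ as $R$-$R$-bimodules, and both summands are stable
under conjugation by $N=N_G(E)$. We write $\pr$ for the projection onto $R$,
also after extension of scalars. Identify $J/J^2$ with $k\ten_{\F_p}E$, and let
$$v:R=k\oplus J\to J/J^2$$
be the canonical map. Define
$$Y=\{a\in R\mid v(a)\notin k\ten_{\F_p}C_E(g)
\text{ for all } g\in G\setminus E\}.$$
This set is stable under conjugation by $N$, multiplication by $k^\times$, and
addition of elements of $k+J^2$.

\begin{Lemma}\label{free}
The set $Y$ is open in the affine space $R$, and its complement has
codimension at least two. For $a\in Y$, the space $X$ is a free
$k[\delta]$-module, where $\delta=\ad(a)$.
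\end{Lemma}

\begin{proof}
By (a), $C_E(g)$ has index at least $p^2$ in $E$ for every $g\notin E$. This
gives the first statement.

Let $E\times E$ act on $G$ by $(e,f)\cdot g=egf$, and let $H_g$ be the
stabiliser of $g$. The span of $EgE$ is isomorphic to the group algebra of the
elementary abelian group $(E\times E)/H_g$. On it, $\delta$ acts as
multiplication by the image of $a\ten 1-1\ten a$. An element of the radical of
such a group algebra which is not in the square of the radical can be taken as
one of the variables of a truncated polynomial ring, so it acts freely. It
therefore suffices to show that $(v(a),-v(a))\notin k\ten_{\F_p}H_g$ for
$g\notin E$. This follows from the definition of $Y$, because
$(e,e^{-1})\in H_g$ if and only if $e\in C_E(g)$.
\end{proof}

Let $a\in Y$, and let $x_1,\dots,x_l$ be a $k[\delta]$-basis of $X$. The
determinant of the vectors $\ad(y)^i(x_j)$, for $0\leq i<p$ and
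$1\leq j\leq l$, is a polynomial function of $y\in R$ which is nonzero at $a$.
So $a$ has a principal open neighbourhood $U\subseteq Y$ on which this
determinant is invertible. We call such sets $U$ {\it charts}. We write $k[U]$
for the coordinate ring of $U$ and $y_U\in k[U]\ten R$ for the tautological
element.

For a commutative $k$-algebra $S$, we call $a\in S\ten R$ {\it regular} if it is
an $S$-valued point of some chart. In that case $S\ten X$ is free over
$S[\delta]$, where $\delta=\ad(a)$. Hence on $S\ten\Lambda$ we have
\begin{equation}\label{kernels}
\begin{aligned}
\mathrm{Im}(\delta)&\subseteq S\ten X,\\
\ker(\delta)&=(S\ten R)\oplus\delta^{p-1}(S\ten X),\\
\ker(\delta^{p-1})&=(S\ten R)\oplus\delta(S\ten X).
\end{aligned}
\end{equation}

\section{On $p$-th powers and centralisers}\label{obstructionsection}

In this section $m$ is a positive integer and $A$ is a lift of $\Lambda$ to
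$k[t]/(t^{m+1})$. A {\it test ring} is a commutative $k[t]$-algebra $T$ in which
$t$ is not a zero divisor. For such a ring we set
$$S=T/tT,\qquad A_j(T)=(T/t^jT)\ten_{k[t]}A\qquad(1\leq j\leq m+1).$$
Thus $A_1(T)=S\ten\Lambda$. For $j\leq m$, multiplication by $t^j$ identifies
$S\ten\Lambda$ with the kernel of $A_{j+1}(T)\to A_j(T)$. A bar denotes
reduction modulo $t$.

\begin{Definition}
An element $a\in A_j(T)$ is {\it admissible} if $\bar a$ is a regular element of
$S\ten R$, if $a^p$ is a scalar, and if every element of $S\ten R$ lifts to an
element of $A_j(T)$ which commutes with $a$.
\end{Definition}

For $j=1$ every regular element is admissible.

\begin{Lemma}\label{split}
Let $a\in A_j(T)$ be admissible, and let $\delta=\ad(a)$. Then
$A_j(T)=B\oplus P$, where $B$ is a free $T/t^jT$-module containing $1$ and
annihilated by $\delta$, and $P$ is a free $(T/t^jT)[\delta]$-module. The modules
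$B$ and $P$ lift $S\ten R$ and $S\ten X$, respectively. In particular, the
centraliser $B\oplus\delta^{p-1}(P)$ of $a$ is a direct summand of the
$T$-module $A_j(T)$.
\end{Lemma}

\begin{proof}
Lift the elements of $E$ to elements commuting with $a$, with $1$ lifted to
$1$, and let $B$ be their span. Lift an $S[\delta]$-basis of $S\ten X$, and let
$P$ be spanned by the images of these lifts under
$1,\delta,\dots,\delta^{p-1}$. Together the two spanning sets reduce to a basis
modulo the nilpotent element $t$, so they form a basis of $A_j(T)$.
\end{proof}

Let $a\in A_m(T)$ be admissible, and choose a preimage
$\tilde a\in A_{m+1}(T)$. For $r\in S\ten R$, choose a lift
$\tilde b\in A_{m+1}(T)$ of $r$ whose image in $A_m(T)$ commutes with $a$. Then
\begin{equation}\label{defects}
\tilde a^p=c+t^mw,\qquad [\tilde a,\tilde b]=t^md
\end{equation}
for some scalar $c$ and some $w,d\in S\ten\Lambda$. We define the
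{\it obstructions} of $a$ by
$$\omega(a)=\pr(w)+S\cdot 1\in S\ten(R/k),\qquad
\partial_a(r)=\pr(d)\in S\ten R.$$

\begin{Proposition}\label{obstruction}
Let $a\in A_m(T)$ be admissible.

\smallskip\noindent (i)
The element $\omega(a)$ and the map $\partial_a$ do not depend on the choices
made. The map $\partial_a$ is an $S$-linear derivation of $S\ten R$, and
$\partial_a(\bar a)=0$.

\smallskip\noindent (ii)
If $\omega(a)=0$ and $\partial_a=0$, then $a$ lifts to an admissible element
$\tilde a$ of $A_{m+1}(T)$. Moreover, every lift to $A_m(T)$ of an element of
$S\ten R$ which commutes with $a$ lifts further to an element commuting with
$\tilde a$.
\end{Proposition}

\begin{proof}
Write $\delta=\ad(\bar a)$. Another choice of $c$ changes $w$ by a scalar.
Replacing $\tilde a$ by $\tilde a+t^my$ changes $w$ by $\delta^{p-1}(y)$, by
(\ref{jacobson}), and it changes $d$ by $[y,r]$. Both elements lie in
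$S\ten X$.

The centraliser of $a$ is a direct summand, by Lemma \ref{split}. So two
choices of $\tilde b$ differ by an element $t\tilde b_1+t^my$, where the image
of $\tilde b_1$ in $A_m(T)$ commutes with $a$. We have
$[\tilde a,t\tilde b_1]=0$, and hence $d$ changes by $\delta(y)\in S\ten X$.
Thus the obstructions are well defined.

Sums, scalar multiples and products of possible choices for $\tilde b$ are
again possible choices, and $\pr$ is a bimodule homomorphism. Hence
$\partial_a$ is an $S$-linear derivation. Taking $\tilde b=\tilde a$ gives
$\partial_a(\bar a)=0$. This proves (i).

Since $\tilde a$ commutes with $\tilde a^p$, we have $\delta(w)=0$. If
$\omega(a)=0$, then by (\ref{kernels}) there is $y$ such that
$w-\delta^{p-1}(y)$ is a scalar. After replacing $\tilde a$ by $\tilde a-t^my$
we may assume that $\tilde a^p$ is a scalar. For any $\tilde b$ as in
(\ref{defects}) we then have
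$$0=\ad(\tilde a)^p(\tilde b)=t^m\delta^{p-1}(d).$$
If $\partial_a=0$, then $d\in S\ten X$, so $d=\delta(y_1)$ for some $y_1$, by
(\ref{kernels}). The element $\tilde b-t^my_1$ commutes with $\tilde a$, which
proves (ii).
\end{proof}

The next result shows that once the tautological element has been lifted, the
obstructions depend only on the reduction modulo $t$. We write $\Der(R)$ for
the space of $k$-linear derivations of $R$. The obstructions of an admissible
element over the test ring $k[U][t]$ lie in $k[U]\ten(R/k)$ and
$k[U]\ten\Der(R)$. They are therefore regular maps from $U$ to $R/k$ and to
$\Der(R)$.

\begin{Proposition}\label{versal}
Let $U$ be a chart, and suppose that $y_U$ has an admissible lift
$a_U\in A_m(k[U][t])$. Let $T$ be a test ring. Let $a\in A_m(T)$ be such that
$a^p$ is a scalar and $\bar a$ is an $S$-valued point of $U$. Then $a$ is
admissible, and $\omega(a)$ and $\partial_a$ are the values at $\bar a$ of the
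regular maps $\omega(a_U)$ and $\partial_{a_U}$.
\end{Proposition}

\begin{proof}
Since $U$ is a principal open subset of $R$, a $k[t]$-algebra homomorphism
$$\varphi:k[U][t]\to T/t^{m+1}T$$
is given by an arbitrary element $\varphi(y_U)$ of $(T/t^{m+1}T)\ten R$ whose
reduction is an $S$-valued point of $U$. We claim that for $1\leq j\leq m$ there
are such a homomorphism $\varphi$ and a unit $u\equiv 1\pmod t$ of $A_m(T)$
with
$$a\equiv u\,\varphi(a_U)\,u^{-1}\pmod{t^j}.$$
For $j=1$ take $u=1$, and let $\varphi(y_U)$ be any lift of $\bar a$.

Suppose that the claim holds for some $j<m$, and write
$$a\equiv u\,\varphi(a_U)\,u^{-1}+t^jy\pmod{t^{j+1}}$$
with $y\in S\ten\Lambda$. Set $\delta=\ad(\bar a)$. Both $a$ and $\varphi(a_U)$
have scalar $p$-th powers, so $\delta^{p-1}(y)$ is a scalar by
(\ref{jacobson}). It also lies in $S\ten X$, so it is zero. By (\ref{kernels})
we have $y=r+\delta(y_1)$ with $r\in S\ten R$.

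Now add $t^j$ times a lift of $r$ to $\varphi(y_U)$. This does not change
$\varphi$ modulo $t^j$. Since $a_U\equiv y_U\pmod t$, it changes $\varphi(a_U)$
by $t^jr$ modulo $t^{j+1}$. Conjugation by a lift of $1-t^jy_1$ then adds
$t^j\delta(y_1)$ modulo $t^{j+1}$. This proves the claim for $j+1$.

For $j=m$ we obtain $a=u\varphi(a_U)u^{-1}$, so $a$ is admissible. Apply
$\varphi$, followed by conjugation with a lift of $u$ to $A_{m+1}(T)$, to the
equations (\ref{defects}) for $a_U$ with $r\in R$. We obtain the equations
(\ref{defects}) for $a$. Since $u\equiv 1\pmod t$, the effect on $w$ and $d$ is
evaluation at $\bar a$.
\end{proof}

\section{Obstructions and invariant forms}\label{polynomialsection}

We keep the notation of the previous section. In the next two propositions we
assume that for every chart $U$ the element $y_U$ has an admissible lift $a_U$
in $A_m(k[U][t])$.

\begin{Proposition}\label{polynomial}
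There are $N$-equivariant polynomial maps
$$W:R\to R/k,\qquad D:R\to\Der(R)$$
with the following property. If $T$ is a test ring and $a\in A_m(T)$ has regular
reduction and scalar $p$-th power, then $\omega(a)=W(\bar a)$ and
$\partial_a=D(\bar a)$. The map $W$ is homogeneous of degree $p$. The map $D$ is
linear, and $D(r)(r)=0$ for all $r\in R$.
\end{Proposition}

\begin{proof}
Every point of $Y$ has an admissible lift in $A_m(k[t])$, obtained by
specialising some $a_U$. If the point lies in two charts, we may apply
Proposition \ref{versal} to this lift and to either chart. It follows that the
maps $\omega(a_U)$ agree on overlaps, and so do the maps $\partial_{a_U}$. They
therefore define regular maps $W$ and $D$ on $Y$. The complement of $Y$ in the
affine space $R$ has codimension at least two, so $W$ and $D$ extend to
polynomial maps on $R$. The stated property follows from Proposition
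\ref{versal}.

The remaining assertions can be checked on the dense subset $Y$. Let
$a\in A_m(k[t])$ be admissible. Conjugating (\ref{defects}) by a lift of an
element of $N$ shows that $W$ and $D$ are equivariant. Replacing $\tilde a$ by
$\lambda\tilde a$, where $\lambda\in k^\times$, multiplies $w$ by $\lambda^p$ and
$d$ by $\lambda$. So $W$ and $D$ are homogeneous of degrees $p$ and $1$. The
last identity follows from Proposition \ref{obstruction} (i).
\end{proof}

\begin{Proposition}\label{additive}
Suppose that $D=0$. Then $W$ is additive and vanishes on $k+J^2$.
\end{Proposition}

\begin{proof}
Let $\bar a\in Y$ and $r\in R$. Choose an admissible lift $a\in A_m(k[t])$ of
$\bar a$, and choose $\tilde a$, $\tilde b$, $c$, $w$, $d$ as in
(\ref{defects}). Since $D=0$, we have $d\in X$. Over the test ring
$k[t,\varepsilon]/(\varepsilon^2)$, formula (\ref{jacobson}) gives
$$(\tilde a+\varepsilon\tilde b)^p
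=c+t^m\bigl(w+\varepsilon\,\ad(\bar a)^{p-2}(d)\bigr).$$
The coefficient of $\varepsilon$ inside the brackets lies in $X$, and
$\bar a+\varepsilon r$ is regular. Hence $W(\bar a+\varepsilon r)=W(\bar a)$ by
Proposition \ref{polynomial}. So all partial derivatives of $W$ vanish. Being
homogeneous of degree $p$, the map $W$ is then linear in the $p$-th powers of
the coordinates. In particular it is additive. Replacing $\tilde a$ by
$\tilde a+1$ does not change $w$, so $W$ vanishes on $k$.

Now suppose in addition that $\bar a$ and $r-1$ lie in $J$. Then $\bar a^p=0$,
so $c$ is divisible by $t$. We pass to the test ring $T=k[s]$ with $t=s^p$, for
which $S=k[s]/(s^p)$. We have $c=\gamma^p$ for some $\gamma\in sT$. The element
$\tilde a_0=\tilde a-\gamma$ satisfies
$$\tilde a_0^p=t^mw,\qquad[\tilde a_0,\tilde b]=t^md.$$
Both $\tilde a_0$ and $\tilde b$ reduce to elements of $S\ten R$, and
$S\ten X$ is a bimodule over this ring. So interchanging two adjacent factors
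in a word in $\tilde a_0$ and $\tilde b$ changes the word by an element of
$t^m(S\ten X)$. Since $r^p=1$, it follows that
$$(\tilde a_0\tilde b)^p\in t^mw+t^m(S\ten X).$$
The reduction $(\bar a-\bar\gamma)r$ of $\tilde a_0\tilde b$ is regular, because
$\bar\gamma$ is nilpotent and $\bar ar\in Y$. Proposition \ref{polynomial} gives
$W((\bar a-\bar\gamma)r)=W(\bar a)$. The left side equals $W(\bar ar)$, since
$\bar\gamma^p=0$. Thus $W(\bar a(r-1))=0$. The set $Y\cap J$ is a dense cone in
$J$, so the products $\bar a(r-1)$ generate $J^2$ additively. Hence $W$ vanishes
on $J^2$.
\end{proof}

\begin{Theorem}\label{lifting}
Suppose that $E$ satisfies conditions (a) and (b) of Theorem \ref{criterion}.
Let $\CO_0$ be $k[[t]]$ or $k[t]/(t^\ell)$ for some $\ell\geq 1$, and let $A$ be
a lift of $\Lambda$ to $\CO_0$. Let $y\in Y$ and $r\in R$, and set
$T=\CO_0[[z]]$. Then $y+zr$ has a lift $a\in T\ten_{\CO_0}A$ such that $a^p$ is
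a scalar and
$$T\ten_{\CO_0}A=B\oplus P.$$
Here $B$ is a free $T$-module containing $1$ and annihilated by
$\delta=\ad(a)$, and $P$ is a free $T[\delta]$-module. Modulo $t$, the modules $B$
and $P$ become $k[[z]]\ten R$ and $k[[z]]\ten X$.
\end{Theorem}

\begin{proof}
We construct compatible admissible lifts of all the $y_U$ modulo $t^m$, by
induction on $m$. For $m=1$ we take $y_U$ itself. Suppose that lifts modulo $t^m$
have been found and that $t^m\neq 0$ in $\CO_0$. Let $W$ and $D$ be the maps of
Proposition \ref{polynomial} for $A/t^{m+1}A$.

For $e,f\in E$ write
$$D(e)(f)\,e^{-1}f^{-1}=\sum_{x\in E}\beta_x(e,f)\,x$$
with $\beta_x(e,f)\in k$. Since $D(e)$ is a derivation, $\beta_x$ is additive in
its second argument. Since $D$ is linear and $D(u)(u)=0$ for all $u\in R$, we
have $\beta_x(e,e)=0$ and $\beta_x(e,f)=-\beta_x(f,e)$. So $\beta_x$ is an
alternating $\F_p$-bilinear map $E\times E\to k$. It is $C_N(x)$-invariant
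because $D$ is $N$-equivariant. By (b), its composite with every $\F_p$-linear
form on $k$ is zero. Hence $D=0$.

Proposition \ref{additive} now shows that $e\mapsto W(e-1)$ is an
$N$-equivariant group homomorphism $E\to R/k$. The images of the elements
$x\neq 1$ of $E$ form a basis of $R/k$, and the coefficient of $x$ in $W(e-1)$
is a $C_N(x)$-invariant homomorphism $E\to k$. By (b) it is zero. As $W$ is
additive, homogeneous and zero on $k$, we conclude that $W=0$.

By Proposition \ref{obstruction} (ii), each $a_U$ lifts to an admissible element
modulo $t^{m+1}$, and the chosen commuting lifts of the elements of $E$ lift
with it. This completes the induction.

Choose a chart $U$ containing $y$. Apply the homomorphism $k[U]\to k[[z]]$
corresponding to $y+zr$, and pass to the limit over $m$ if $\CO_0=k[[t]]$. This
yields $a$, together with lifts of the elements of $E$ which commute with $a$.
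The decomposition is obtained as in Lemma \ref{split}, using Nakayama's lemma.
\end{proof}

\section{Lifts of principal blocks}\label{proofsection}

\begin{proof}[Proof of Theorem \ref{criterion}]
Condition (b) implies that $E\neq G$ and that $E$ has rank at least two.

There is a complete discrete valuation ring $\CO'\supseteq\CO$ with uniformiser
$\pi$ and algebraically closed residue field, by \cite[Theorem 29.1]{Mat}. We
have $p\CO'\cap\CO=p\CO$, and finite representation type is preserved by
extensions of algebraically closed fields. So we may assume that $k$ is
algebraically closed. By Cohen's structure theorem, $\CO_0=\CO/p\CO$ is then of
the form $k[[t]]$ or $k[t]/(t^\ell)$.

Let $b_0$ be the principal block idempotent of $kG$. Since $C_G(E)=E$, the
restriction of $\pr$ to $Z(kG)$ is the Brauer homomorphism at $E$. It maps $b_0$
to a nonzero idempotent of the local algebra $R$, so $\pr(b_0)=1$.

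Form the product of $A$ with the nonprincipal blocks of $\CO G$, and let
$\hat A$ be its reduction modulo $p$. This is a lift of $\Lambda$ to $\CO_0$. It
has a central idempotent $f$ lifting $b_0$ with $f\hat A=A/pA$.

Choose $y\in Y\cap J$ and $r\in J$ such that $v(y)$ and $v(r)$ are linearly
independent. Then $y^{p-1}r\neq 0$. Let $T$, $a$, $B$, $P$ be given by Theorem
\ref{lifting} for $\hat A$, and write $\hat A_T=T\ten_{\CO_0}\hat A$.

\smallskip\noindent (i)
Suppose that $\lambda\,\Id_A$ factors through a projective bimodule. Then it
factors through the surjective multiplication map $A\ten_\CO A\to A$. Hence
there is $\xi\in\hat A_T\ten_T\hat A_T$ with $a\xi=\xi a$ whose image under
multiplication is $\lambda f$.

The operator $\eta\mapsto a\eta-\eta a$ makes $\hat A_T\ten_T\hat A_T$ a
$T[\delta]$-module. This module is free. Indeed, this can be checked modulo
$(t,z)$, where it holds because $\Lambda\ten\Lambda$ is a free
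$k[E\times E]$-module and $(v(y),-v(y))\neq 0$. So $\xi$ lies in the image of
$\delta^{p-1}$. Applying the multiplication map gives
$$\lambda f\in\delta^{p-1}(\hat A_T)\subseteq P.$$
The component of $f$ in the free $T$-module $B$ reduces to $\pr(b_0)=1$. It
follows that $\lambda$ is zero in $T$, that is, $\lambda\in p\CO$.

\smallskip\noindent (ii)
Here $\CO=\CO_0=k[[t]]$ and $T=k[[t,z]]$. A prime will denote differentiation
with respect to $z$. Write $a^p=c\in T$. Then
$$c'=\sum_{i=0}^{p-1}a^ia'a^{p-1-i}=\delta^{p-1}(a')\in B\cap P=0.$$
Also $t$ divides $c$, since $(y+zr)^p=0$. Thus $c\in t\,k[[t,z^p]]$. Enlarge $T$
to $k[[s,z]]$, where $s^p=t$, and extend $B$ and $P$ accordingly. Then
$c=\gamma^p$ for some $\gamma\in sT$. After replacing $a$ by $a-\gamma$, which
does not change $\delta$, we have
$$a^p=0,\qquad a\equiv y+zr\pmod s.$$

Suppose that $\bar K\ten_\CO A$ has finite representation type. Regard $T$ as a
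subring of $L=\bar K((z))$. By Lemma \ref{finitetype}, applied to $fa$, there
are $u_1,u_2\in L\ten_\CO A$ with $fa'=u_1a+au_2$. Since $a^p=0$, we get
$$a^{p-1}fa'=a^{p-1}u_1a=-\delta(a^{p-1}u_1)\in L\ten_TP.$$
So the component of $a^{p-1}fa'$ in $B$ is zero. But modulo $(s,z)$ this
component is $\pr(y^{p-1}b_0r)=y^{p-1}r\neq 0$. This contradiction proves (ii).
\end{proof}

\section{Finite simple groups}\label{groupsection}

In this section (a) and (b) refer to the conditions in Theorem
\ref{criterion}, and $N=N_G(E)$.

\begin{Proposition}\label{linear}
Let $n\geq 7$ and $\PSL_n(q)\leq G\leq\PGL_n(q)$. Then $G$ has a subgroup $E$
satisfying (a) and (b).
\end{Proposition}

\begin{proof}
Let $V=\F_q^n$, let $V_1$ be a subspace of dimension $2$, and set $V_2=V/V_1$.
Regard $M=\Hom_{\F_q}(V_2,V_1)$ as a space of endomorphisms of $V$. Let $E$ be
the image in $G$ of the group $1+M\cong M$.

Suppose that the image of $g\in\GL(V)$ centralises a subgroup of index at most
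$p$ in $E$. A scalar multiple of a unipotent element is unipotent only if the
scalar is $1$. So $g$ commutes with all elements of an $\F_q$-subspace $M_0$ of
codimension at most one in $M$. For $w\in V\setminus V_1$, the elements of $M$
annihilating $w$ form a subspace of codimension two. Hence $V_1$ is the common
kernel of the elements of $M_0$, and $g$ stabilises $V_1$.

Let $g_i$ be the map induced by $g$ on $V_i$. The endomorphism
$\theta:e\mapsto g_1e-eg_2$ of $M$ has rank at most one. If $g_1$ is not a
scalar, choose $u\in V_1$ with $g_1u\notin\F_qu$. Then $\theta$ is injective on
$\Hom_{\F_q}(V_2,\F_qu)$, which is impossible. So $g_1$ is a scalar $\mu$. The
rank of $\theta$ is now twice the rank of $\mu-g_2$, whence $g_2=\mu$. Thus
$g\in\mu(1+M)$, which proves (a).

For (b), identify $E$ with $V_2^*\oplus V_2^*$ as a module for $\SL(V_2)$, whose
image in $G$ lies in $N$. For a subspace $Q$ of $V_2^*$ of dimension at most
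$3$, let $H(Q)$ be its pointwise stabiliser in $\SL(V_2)$. Since
$\dim V_2\geq 5$, the group $H(Q)$ is transitive on $V_2^*\setminus Q$. An
$H(Q)$-invariant additive map $V_2^*\to\F_p$ is therefore constant on
$V_2^*\setminus Q$. This set generates $V_2^*$ and contains three elements of
the form $w$, $w'$, $w+w'$. So the map is zero.

Let $x=(x_1,x_2)\in E$. A $C_N(x)$-invariant linear form on $E$ is invariant
under $H(\langle x_1,x_2\rangle)$, so it vanishes on both summands. Let $\beta$
be a $C_N(x)$-invariant bilinear form, and let $u$ belong to one of the
summands. Then $\beta(u,-)$ is invariant under $H(\langle x_1,x_2,u\rangle)$, so
it vanishes too. Hence $\beta=0$.
\end{proof}

\begin{Proposition}\label{chevalley}
Each group in parts (ii) and (iii) of Theorem \ref{simple} has a subgroup $E$
satisfying (a) and (b).
\end{Proposition}

\begin{proof}
We use standard facts on Chevalley groups; see \cite{GLS}. Let $\Phi$ be the
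root system of $G$, with $(\alpha,\alpha)=2$ for all roots. Choose a minuscule
weight $\varpi$ as in the table below, in Bourbaki's numbering. The last row
gives the order $d$ of $2\varpi$ modulo the root lattice.
$$\begin{array}{c|cccccc}
\Phi & A_2 & A_3 & A_4 & A_5 & D_n\ (n\text{ odd}) & E_6\\ \hline
\varpi & \varpi_1 & \varpi_1 & \varpi_2 & \varpi_2 & \varpi_n & \varpi_1\\
d & 3 & 2 & 5 & 3 & 2 & 3
\end{array}$$
Set $\Psi=\{\gamma\in\Phi\mid(\gamma,\varpi)=1\}$ and
$\Phi_0=\{\alpha\in\Phi\mid(\alpha,\varpi)=0\}$. The set $\Psi$ spans the same
real vector space as $\Phi$. It is a single orbit of the Weyl group of $\Phi_0$,
and distinct elements of $\Psi$ have inner product $0$ or $1$.

Let $E$ be the product of the root subgroups for the roots in $\Psi$. This is
the unipotent radical of the maximal parabolic subgroup $N$, and $C_G(E)=E$ by
\cite[Theorem 2.6.5]{GLS}. It is an $\F_q$-space with basis
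$\{e_\gamma\mid\gamma\in\Psi\}$, on which $N$ acts linearly. For
$\alpha\in\Phi_0$, the root element $x_\alpha(c)$ sends $e_\gamma$ to
$e_\gamma\pm ce_{\gamma+\alpha}$ if $\gamma+\alpha$ is a root, and it fixes
$e_\gamma$ otherwise.

\smallskip\noindent {\it Condition (a).}
We must show that $|E:C_E(g)|\geq p^2$ for $g\notin E$. First let $g\notin N$.
By the Bruhat decomposition, $|E\cap gEg^{-1}|=q^{|\Psi\cap w\Psi|}$ for some $w$
in the Weyl group with $w\varpi\neq\varpi$. Let $h\geq 3$ be the Coxeter number.
The identity $\sum_{\gamma\in\Phi}(\gamma,\varpi)\gamma=2h\varpi$ shows that the
roots in $\Psi$ have sum $h\varpi$. If $|\Psi\setminus w\Psi|\leq 1$, then
$h(\varpi-w\varpi)$ is a difference of two roots, so it has length at most
$2\sqrt2$. This is impossible, as $\varpi-w\varpi$ is a nonzero element of the
root lattice. Since $C_E(g)\leq E\cap gEg^{-1}$, we get $|E:C_E(g)|\geq q^2$.

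Now let $g\in N\setminus E$. Then $C_E(g)$ is a proper $\F_q$-subspace of $E$,
which suffices if $q\neq p$. So we may assume that $\Phi$ is not $A_2$ or $A_3$,
and we must show that $g-1$ does not have rank one on $E$. For
$\alpha\in\Phi_0$, the number of $\gamma\in\Psi$ with $\gamma+\alpha\in\Psi$ is
at least two. Explicitly, it is $2$ or $n-2$ in type $A_{n-1}$, it is $n-2$ in
type $D_n$, and it is $4$ in type $E_6$. Consequently there is a relation
$\gamma_1+\gamma_2=\gamma_3+\gamma_4$ between four distinct roots of $\Psi$. By
transitivity, every root of $\Psi$ occurs in such a relation.

If $g-1$ has rank one, then $g$ acts on $\bar\F_p\ten_{\F_q}E$ as a semisimple
or as a unipotent element of the algebraic Levi subgroup. In the first case
some element of the maximal torus takes the value $1$ on all but exactly one of
the roots in $\Psi$, contrary to the relations just found. In the second case
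we use that the closure of any nontrivial unipotent class contains a nontrivial
root element. Since $x_\alpha(1)-1$ has rank at least two, so does $g-1$. This
proves (a).

\smallskip\noindent {\it Condition (b).}
We first show that every $x\in E$ is $N$-conjugate to a linear combination of
elements $e_{\beta_1},\dots,e_{\beta_j}$ with pairwise orthogonal roots
$\beta_i$, where $j\geq 0$. Suppose that $e_\beta$ occurs in $x$, and let
$\gamma\in\Psi$ satisfy $(\gamma,\beta)=1$. A suitable element
$x_{\gamma-\beta}(c)$ makes the coefficient of $e_\gamma$ zero. The only other
coefficients it changes belong to roots orthogonal to $\beta$. So we can clear
all such $\gamma$, and then continue in the system of roots orthogonal to
$\beta$, whose root elements fix $e_\beta$.

Assume that $x$ has this form, and set $\eta=2\varpi-\beta_1-\dots-\beta_j$.
Then $(\beta_i,\eta)=0$ for all $i$, and $(\gamma,\eta)\leq 2$ for all
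$\gamma\in\Psi$. We also have $\eta=\varpi+w\varpi$, where $w$ is the product of
the reflections in the $\beta_i$. Since $\varpi$ is minuscule, this gives
$(\gamma,\eta)\geq 0$ for all $\gamma\in\Psi$. Finally $\eta\neq 0$, because
$d>1$. So the span $E_+$ of the $e_\gamma$ with $(\gamma,\eta)>0$ is nonzero.

We claim that the $C_N(x)$-conjugates of $E_+$ generate $E$. Let
$\gamma\in\Psi$ with $(\gamma,\eta)=0$. Then $\gamma$ does not maximise
$(-,\eta)$ on its orbit $\Psi$ under the Weyl group of $\Phi_0$. So $\gamma$ and
$\eta$ do not lie in a common closed Weyl chamber for $\Phi_0$, and there is
$\alpha\in\Phi_0$ with $(\gamma,\alpha)=-1$ and $(\eta,\alpha)>0$. No
$\beta_i-\alpha$ is a root, since it would be an element of $\Psi$ having
negative inner product with $\eta$. Hence the elements $x_{-\alpha}(c)$ fix $x$.
They send $e_{\gamma+\alpha}\in E_+$ to $e_{\gamma+\alpha}\pm ce_\gamma$, which
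proves the claim.

Write $q=p^f$. Let $\zeta$ generate $\F_q^\times$, and set $\mu=\zeta^d$. As
$d\eta$ lies in the root lattice, which we identify with the coroot lattice,
$G$ has a torus element $\tau$ multiplying each $e_\gamma$ by
$\mu^{(\gamma,\eta)}$. It fixes $x$ and acts trivially on a complement of $E_+$.
Its eigenvalues on $\bar\F_p\ten_{\F_p}E_+$ have the form $\mu^{ap^i}$ with
$a\in\{1,2\}$. Since $q>121$, the order of $\mu$ is at least
$$(q-1)/5>2\sqrt q+2.$$
So none of these eigenvalues is $1$. Suppose that the product of two of them is
$1$. After applying a power of the Frobenius map, and interchanging the factors
if necessary, we get $\mu^{ap^i+b}=1$ with $a,b\in\{1,2\}$ and
$0\leq i\leq f/2$. This also contradicts the bound on the order of $\mu$.

It follows that $E_+$ lies in the kernel of every $\tau$-invariant
$\F_p$-linear form on $E$, and in the radical of every $\tau$-invariant
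alternating $\F_p$-bilinear form. For a $C_N(x)$-invariant form, the kernel or
radical is $C_N(x)$-stable, so it equals $E$ by the claim. This proves (b).
\end{proof}

\begin{Proposition}\label{sporadic}
For $p=2$, each of the groups $2^4\rtimes A_7$ (with faithful action), $M_{23}$
and $McL$ has a subgroup $E$ of order $16$ satisfying (a) and (b).
\end{Proposition}

\begin{proof}
We take the group-theoretic data from \cite{Atlas}. Let $H=E\rtimes A_7$, where
$E=\F_2^4$. The group $A_7$ is transitive on the nonzero vectors, and the
stabiliser $L$ of a nonzero vector $x$ is isomorphic to $\GL_3(2)$. The $105$
involutions of $A_7$ are conjugate, and the $105$ transvections of $\GL_4(2)$
generate $\GL_4(2)$. So $A_7$ contains no transvection, and (a) holds in $H$.

The simple group $L$ acts faithfully on $V=E/\langle x\rangle$. The extension
$E$ of $V$ by $\langle x\rangle$ does not split, since otherwise the involutions
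of $L$ would be transvections on $E$. So $V$ is the only simple quotient of the
$L$-module $E$. It is not isomorphic to either of the composition factors
$\F_2$ and $V^*$ of $E^*$. Hence $\Hom_L(E,\F_2)=0$ and $\Hom_L(E,E^*)=0$. This
gives (b) in $H$, and therefore in any group containing $H$.

Both $M_{23}$ and $McL$ contain $H$ as a maximal subgroup, so that $N=H$. It
remains to show that $C_G(F)\leq N$ for every subgroup $F$ of order $8$ in $E$.
Choose $1\neq x\in F$. In $M_{23}$ we have $|C_G(x)|=2688=|C_N(x)|$, and we are
done.

In $McL$ we have $C_G(x)\cong 2{\cdot}A_8$. The noncentral involutions of this
group map to permutations of cycle type $2^4$. So $E/\langle x\rangle$ is a
regular subgroup of $A_8$, and $F/\langle x\rangle$ is a four-group with two
regular orbits. The centraliser of this four-group in $S_8$ has order $32$, and
so does its centraliser in the normaliser $\mathrm{AGL}_3(2)$ of
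$E/\langle x\rangle$. Hence $C_G(F)$ normalises $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $A$ be a lift of $kG$ to $\CO=k[[t]]$. An idempotent $f\in A$ lifting the
principal block idempotent is central, since $fA(1-f)$ and $(1-f)Af$ vanish by
Nakayama's lemma. So $A$ has a direct factor lifting the principal block. The
principal blocks of $\GL_n(q)$ and $\SL_n(q)$ are isomorphic to those of
$\PGL_n(q)$ and $\PSL_n(q)$, because the centres have order prime to $p$.
Theorem \ref{criterion} (ii) and Propositions \ref{linear}--\ref{sporadic} now
show that $\bar K\ten_\CO A$ has infinite representation type. In particular,
$K\ten_\CO A$ is not separable.

If $k$ is perfect, then $[K:K^p]=p$, so every finite extension of $K$ is
generated by one element. A semisimple $K$-algebra therefore becomes over
$\bar K$ a product of matrix algebras over rings of the form
$\bar K[x]/(x^{p^i})$. Such a product has finite representation type, so
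$K\ten_\CO A$ is not semisimple.
\end{proof}

\section{Examples}\label{examplesection}

We close with three examples which show the roles of the two hypotheses of
Theorem \ref{criterion} and of the characteristic of $\CO$. Here $k$ is
algebraically closed.

\begin{Example}
Condition (a) cannot be weakened to $C_G(E)=E$. Let $E$ be a regular elementary
abelian subgroup of the symmetric group $G$ of degree $p^r$, where $r\geq 4$.
Then $C_G(E)=E$ and $N_G(E)/E\cong\GL_r(p)$. Condition (b) holds by the argument
in Proposition \ref{linear}, using subspaces of dimension at most two. However,
the Iwahori--Hecke algebra with parameter $1+t$ is a lift of $kG$ to $k[[t]]$
which is split semisimple over $k((t))$; compare \cite{GS2}. Here the
transvections in $\GL_r(p)$ centralise subgroups of index $p$ in $E$. So the
complement of $Y$ has codimension one, and the obstructions can have poles.
\end{Example}

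\begin{Example}
Condition (b) cannot be omitted. Let $G=\F_q\rtimes\F_q^\times$ with $q\geq p^2$,
and let $E=\F_q$. Every nontrivial element of $E$ has centraliser $E$, so (a)
holds and (b) fails. By \cite{GS1}, the algebra $kG$ has a separable
deformation.
\end{Example}

\begin{Example}
In unequal characteristic, Theorem \ref{lifting} applies only modulo $p$. To see
what happens at the next step, let $\CO$ be unramified of characteristic zero,
and let $A=\CO G$. Lift $a\in kE$ to $\tilde a\in\CO E$, and write
$\tilde a^p=c+pw$ with $c\in\CO$. As before, the image of $w$ in $R/k$ is an
$N$-equivariant polynomial function of $a$, homogeneous of degree $p$. But its
differential at $a$ sends $r$ to the class of $a^{p-1}r$, so it is not zero.
Thus the analogue of Proposition \ref{additive} fails, and condition (b) no
longer forces the obstruction to vanish. This is where the lift $\CO G$ differs
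from every lift of $kG$ in characteristic $p$.
\end{Example}

\begin{thebibliography}{99}

\bibitem{ABR} M. Antrobus, B. Briggs, and L. Rubio y Degrassi, {\em Outer
derivations on blocks of group algebras}, arXiv:2601.09602 (2026).

\bibitem{BG} N. Barnea and Y. Ginosar, {\em A separable deformation of the
quaternion group algebra}, Proc. Amer. Math. Soc. {\bf 136} (2008), 2675--2681.

\bibitem{Broue} M. Brou\'e, {\em Equivalences of blocks of group algebras}, in:
Finite dimensional algebras and related topics, Kluwer (1994), 1--26.

\bibitem{BrPu} M. Brou\'e and L. Puig, {\em Characters and local structure in
$G$-algebras}, J. Algebra {\bf 63} (1980), 306--317.

\bibitem{Carl} J. F. Carlson, {\em The varieties and the cohomology ring of a
module}, J. Algebra {\bf 85} (1983), 104--143.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, and
R. A. Wilson, {\em Atlas of Finite Groups}, Oxford University Press (1985).

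\bibitem{Dade} E. C. Dade, {\em Endo-permutation modules over $p$-groups, II},
Ann. Math. {\bf 108} (1978), 317--346.

\bibitem{DF} J. D. Donald and F. J. Flanigan, {\em A deformation-theoretic
version of Maschke's theorem for modular group algebras: the commutative case},
J. Algebra {\bf 29} (1974), 98--102.

\bibitem{FJL} P. Fleischmann, I. Janiszczak, and W. Lempken, {\em Finite groups
have local non-Schur centralizers}, Manuscripta Math. {\bf 80} (1993),
213--224.

\bibitem{Ger} M. Gerstenhaber, {\em On the deformation of rings and algebras},
Ann. Math. {\bf 79} (1964), 59--103.

\bibitem{GGi} M. Gerstenhaber and A. Giaquinto, {\em Compatible deformations},
Contemp. Math. {\bf 229} (1998), 159--168.

\bibitem{GGS} M. Gerstenhaber, A. Giaquinto, and M. E. Schaps, {\em The
Donald--Flanigan problem for finite reflection groups}, Lett. Math. Phys.
{\bf 56} (2001), 41--72.

\bibitem{GGr} M. Gerstenhaber and D. J. Green, {\em A group-theoretic
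consequence of the Donald--Flanigan conjecture}, J. Algebra {\bf 166} (1994),
356--363.

\bibitem{GS1} M. Gerstenhaber and M. E. Schaps, {\em The modular version of
Maschke's theorem for normal abelian $p$-Sylows}, J. Pure Appl. Algebra
{\bf 108} (1996), 257--264.

\bibitem{GS2} M. Gerstenhaber and M. E. Schaps, {\em Hecke algebras, $U_qsl_n$,
and the Donald--Flanigan conjecture for $S_n$}, Trans. Amer. Math. Soc.
{\bf 349} (1997), 3353--3371.

\bibitem{Gin} Y. Ginosar, {\em Separable deformations of the generalized
quaternion group algebras}, arXiv:1902.04296 (2019).

\bibitem{GA} Y. Ginosar and A. Amsalem, {\em An inductive method for separable
deformations}, arXiv:2306.16727 (2023).

\bibitem{GLS} D. Gorenstein, R. Lyons, and R. Solomon, {\em The Classification
of the Finite Simple Groups, Number 3}, Math. Surveys Monogr. {\bf 40.3}, Amer.
Math. Soc. (1998).

\bibitem{Lin} M. Linckelmann, {\em Integrable derivations and stable
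equivalences of Morita type}, Proc. Edinb. Math. Soc. {\bf 61} (2018),
343--362.

\bibitem{Mat} H. Matsumura, {\em Commutative Ring Theory}, Cambridge Studies
Adv. Math. {\bf 8}, Cambridge University Press (1986).

\bibitem{Scha} M. Schaps, {\em A modular version of Maschke's theorem for groups
with cyclic $p$-Sylow subgroup}, J. Algebra {\bf 163} (1994), 623--635.

\bibitem{Schl} M. Schlessinger, {\em Rigidity of quotient singularities},
Invent. Math. {\bf 14} (1971), 17--26.

\end{thebibliography}
\end{document}
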